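\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[FRSB for the quantum SK model]{Full Replica Symmetry Breaking throughout the Glass Phase of the Quantum Sherrington--Kirkpatrick Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Sherrington--Kirkpatrick model in a transverse field has full replica symmetry breaking (FRSB) at every point of its spin glass phase. At any temperature and field, a Parisi measure is either the point mass at zero or has a smooth positive density on $(0,\kappa q_{\rm EA})$, where $q_{\rm EA}$ is the top of its support and $\kappa>0$ is a universal constant. Near the critical line the support is the whole interval $[0,q_{\rm EA}]$. We also show that these scalar measures give the free energy and, after a vanishing perturbation, the limiting overlap distributions of the quantum Gibbs state along a set of system sizes of density one.
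\end{abstract}
\maketitle

\section{Introduction and main results}

The Sherrington--Kirkpatrick (SK) model in a transverse field is the basic mean field model of a quantum spin glass. Without the field, Parisi's solution predicts a continuum of overlaps at low temperature \cite{MPV}. Zhou \cite{Zhou} proved this just below the critical temperature, and Lopatto \cite{Lop} proved it at all lower temperatures.

The transverse field lets the system tunnel between classical states. Whether this restores replica symmetry in all or part of the glass phase has been debated since the late 1980s \cite{RCC,TLK,GL,Young}. We show that it does not, and that finitely many steps of symmetry breaking never suffice: wherever the Parisi measure is nontrivial, its support contains an interval.

\subsection{Background: the quantum SK model and its Parisi measures}
Fix an inverse temperature $\beta>0$ and a field $b>0$. With independent standard Gaussians $g_{ij}$ and Pauli matrices $S_i^x,S_i^z$, set
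\[
H_N=-U_N(S^z)-b\sum_{i\le N}S^x_i,\qquad U_N(\tau)=\frac1{\sqrt{2N}}\sum_{i,j\le N}g_{ij}\tau_i\tau_j .
\]
The free energy $p=\lim_N N^{-1}\E\log\operatorname{Tr}e^{-\beta H_N}$ exists \cite{Cra,MW1}. At $b=0$ the critical point is $\beta=1$.

Let $\T=\mathbb R/\beta\mathbb Z$. Let $\nu$ be the measure on paths $\sigma:\T\to\{\pm1\}$ that gives weight $b^k\,dt_1\cdots dt_k$ to each of the two paths with jumps at $t_1<\dots<t_k$, for even $k$. Then
\[
\operatorname{Tr}e^{-\beta H_N}=\int\exp\Big(\int_\T U_N(\sigma(t))\,dt\Big)\,d\nu^{\otimes N}(\sigma).
\]
We write $\la\cdot\ra$ for averages over independent samples from the associated Gibbs measure. The self-overlap and the overlap are
\[
Q(s,t)=\tfrac1N\,\sigma(s)\cdot\sigma(t),\qquad R(s,t)=\tfrac1N\,\sigma^1(s)\cdot\sigma^2(t),\qquad R=R(0,0).
\]
Thus $R$ is the overlap of two independent measurements of $S^z$ in the Gibbs state.

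Denote the inner product and norm of $L^2(\T^2)$ by $(\cdot,\cdot)$ and $\|\cdot\|$, and identify an even function $L$ on $\T$ with the kernel $L(s-t)$. For continuous $L$ and $h\in\mathbb R$, define the one-spin free energy
\[
\Lambda_L(h)=\log\int\exp\Big(\tfrac12(L,\sigma\otimes\sigma)+h\int_\T\sigma\Big)d\nu(\sigma).
\]
Let $\la\cdot\ra_{L,h}$ be its Gibbs average and put $G_L(t)=\la\sigma(0)\sigma(t)\ra_{L,0}$.

Given an even continuous $K$ and a probability measure $\mu$ on $[0,1]$, put $m(u)=\beta\mu([0,u])$ and $q_\mu=\max\supp\mu$. Let $\Phi$ solve the Parisi PDE
\begin{equation}\label{PDE}
\partial_u\Phi+\tfrac12\big(\partial_x^2\Phi+m(u)(\partial_x\Phi)^2\big)=0,\qquad \Phi(1,x)=\beta^{-1}\Lambda_{K-1}(x).
\end{equation}
Note that $\Phi(u,\cdot)=\beta^{-1}\Lambda_{K-u}$ for $u\ge q_\mu$. Let $dX_u=m(u)\partial_x\Phi(u,X_u)\,du+dW_u$ with $X_0=0$, where $W$ is a Brownian motion. The Parisi functional is
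\[
\cP(K,\mu)=\beta\Phi(0,0)-\frac14\|K\|^2+\frac{\beta^2}4\int q^2\,d\mu(q).
\]
We call $(K,\mu)$ a \emph{Parisi pair}, and $\mu$ a \emph{Parisi measure}, if
\begin{gather}
\cP(K,\mu)=\min_{\mu'}\cP(K,\mu')=p,\label{P1}\\
K(t)=\E\la\sigma(0)\sigma(t)\ra_{K-q_\mu,\,X_{q_\mu}}\ \ge\ q_\mu\qquad(t\in\T).\label{P2}
\end{gather}
At $b=0$ one has $K\equiv1$, and this is the usual definition. Theorem \ref{overlap} below shows that Parisi pairs exist and describe the Gibbs state. As in \cite{Zhou}, $\mu$ is called FRSB if its support contains an interval.

\subsection{Main results}

\begin{theorem}\label{main}
There is a universal constant $\kappa>0$ with the following property. Let $\beta,b>0$ and let $(K,\mu)$ be a Parisi pair with $\mu\ne\delta_0$. Then:
\begin{enumerate}[(i)]
\item $[0,\kappa q_\mu]\subset\supp\mu$. On $[0,\kappa q_\mu)$ the measure $\mu$ has a smooth density, which is positive on $(0,\kappa q_\mu)$.
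\item $\int_\T K-\beta\int q\,d\mu=1$.
\item $\mu([0,q])\le 1/(\beta(q_\mu-q))$ for every $q<q_\mu$ in $\supp\mu$.
\end{enumerate}
\end{theorem}

The region where Theorem \ref{main} applies is the glass phase predicted in physics \cite{BM,MH}. Put $K^{(0)}=0$ and $K^{(n+1)}=G_{K^{(n)}}$. By Griffiths' inequalities these uniformly Lipschitz functions increase to a solution $K_\circ$ of $K_\circ=G_{K_\circ}$. The number $\chi=\int_\T K_\circ$ is nonincreasing and lower semicontinuous in $b$. Hence there is $b_c(\beta)$ such that $\chi>1$ exactly when $b<b_c(\beta)$. Since $\tanh(\beta b)/b=\int K^{(1)}\le\chi\le\beta$, we have $b_c(\beta)>0$ exactly when $\beta>1$. We shall see that $b_c\le2$.

\begin{corollary}\label{phase}
\begin{enumerate}[(a)]
\item If $b<b_c(\beta)$, every Parisi measure is FRSB. The infimum $q_*$ of $q_\mu$ over all Parisi measures is positive, and $q_*\ge(\tanh^2(\beta b)-b^2)/3$.
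\item If $b\ge b_c(\beta)$, the only Parisi measure is $\delta_0$.
\item For each $\beta>1$ and all $b<b_c(\beta)$ close enough to $b_c(\beta)$, every Parisi measure has support $[0,q_\mu]$. It consists of a smooth density on $[0,q_\mu)$ and an atom at $q_\mu$.
\end{enumerate}
\end{corollary}

To identify the overlap distribution we add a perturbation that leaves the free energy unchanged. Let $V_j$, $j\ge1$, be independent centered Gaussian fields on $\{\pm1\}^N$ with covariance $(\tau\cdot\tau'/N)^j$. For $k\ge0$ let $y_k(t)=\cosh(k(t-\beta/2))/\cosh(k\beta/2)$ on $[0,\beta]$. Given parameters $\mathbf x=(x_j,x_k')$ in $[1,2]$, add to the exponent of the path integral the term
\begin{equation}\label{pert}
N^{1/3}\sum_{j\ge1}2^{-j}x_j\int_\T V_j(\sigma(t))\,dt+N^{2/3}\sum_{k\ge0}2^{-k}x'_k\,(y_k,Q).
\end{equation}
The first sum is the usual generic perturbation. The second couples each spin weakly to a bath of oscillators. For the perturbed measure, let $K_N(t)=\E\la Q(0,t)\ra$ and let $\mu_N$ be the law of $R$ under $\E\la\cdot\ra$.

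\begin{theorem}\label{overlap}
For all $\beta,b>0$ there are a set $\mathcal N\subset\mathbb N$ of density one and parameter sets $\Omega_N$, whose product Lebesgue measure tends to one, such that the following holds. For any choice of $\mathbf x^N\in\Omega_N$, the sequence $(K_N,\mu_N)_{N\in\mathcal N}$ is relatively compact for uniform and weak convergence, and all its limit points are Parisi pairs.
\end{theorem}

For the unperturbed model we obtain a continuum of overlaps at no cost in free energy.

\begin{corollary}\label{nogap}
Let $b<b_c(\beta)$. For every open interval $I$ that meets $[-\kappa q_*,\kappa q_*]$, the unperturbed Gibbs state satisfies $\lim_{N\to\infty}N^{-1}\E\log\la\mathbf 1\{R\in I\}\ra=0$.
\end{corollary}

\subsection{Earlier related works}
For the classical model, Auffinger and Chen \cite{AC} found the optimality conditions that we use. They also showed that $0$ is in the support and that $\mu$ is smooth on any interval in its support. Zhou \cite{Zhou} proved that the support is an interval for $\beta$ slightly above $1$. Lopatto extended this to all $\beta>1$ \cite{Lop} and treated a longitudinal field \cite{Lop2}, and H.-B. Chen \cite{Chen0} treated zero temperature. Pei \cite{Pei} gave another proof that $0$ is not isolated in the support. Aronow and Lopatto \cite{AL} identified the overlap structure without a genericity assumption.

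For $b>0$, the free energy was computed for $\beta<1$ in \cite{LRRS}. In general it is given by a limit of vector spin formulas \cite{AB}, and by the operator-valued Parisi formula of Manai and Warzel \cite{MW1}. In \cite{MW1} the order parameter is reduced to a kernel and a time-independent overlap, under the assumption that the self-overlap is self-averaging. Glass order at low temperature and small field was proved in \cite{LMRW}, and a computer-assisted instability result appears in \cite{IFS}. Manai and Warzel also proved absence of order at large field \cite{MW3} and found the phase boundary of a self-overlap-corrected model \cite{MW2}. We know of no earlier proof of FRSB at any $b>0$.

\subsection{More discussion about the FRSB phase}
Replica symmetry was proposed for the whole quantum glass phase in \cite{RCC}, and for a region next to the critical line in \cite{TLK}. Corollary \ref{phase} excludes both scenarios. Part (ii) of Theorem \ref{main} says that the local static susceptibility stays at its critical value throughout the glass phase. Part (iii) explains why the ground state can look replica symmetric. For fixed $b<1$ and $\beta\to\infty$, the length of the interval $[0,\kappa q_\mu]$ stays bounded below, while its mass is $O(1/\beta)$. This agrees with the Landau theory of \cite{RSY}.

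Three points remain open. Away from the critical line we do not exclude gaps above $\kappa q_\mu$. We do not prove that the Parisi pair is unique, so our statements are made for all pairs. Finally, Theorem \ref{overlap} uses the perturbation \eqref{pert} and a set of sizes of density one.

\subsection{Proof ideas}
The classical proofs use special properties of the terminal condition $\log\cosh$. For example, \cite{Lop} needs the susceptibility to be a concave function of the magnetization, which fails even for a free spin in a transverse field. Here the terminal condition depends on the unknown kernel $K$.

Our first observation is that reflection positivity in imaginary time forces $K\ge q_\mu$. The one-spin model with kernel $K-q_\mu$ is therefore a ferromagnet, and it obeys the Griffiths--Hurst--Sherman (GHS) inequality \cite{GHS}. Reflection positivity also makes $R(s,t)$ independent of time, which is why the order parameter is scalar.

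We then show that the GHS inequality alone forces FRSB. Following Zhou, we distinguish long and short gaps in the support near the origin. For short gaps we use her idea that the third derivative of the self-consistency function is positive, and we make it uniform with a Hardy inequality. Long gaps are the main difficulty, because far from criticality there is no reference measure to compare with. We exclude them by a functional inequality for tilted Gaussian measures (Theorem \ref{hermite}). Its proof expands the square root of the density in Hermite polynomials.

\section{Proof of Theorem \ref{main}}

\subsection{Properties of Parisi measures}
For $L\ge0$, the measure $\la\cdot\ra_{L,h}$ is a limit of ferromagnetic Ising models on $M$ equally spaced points of $\T$. The couplings are $(\beta/M)^2L(s-t)$, plus $-\frac12\log\tanh(\beta b/M)$ between neighbors. So the inequalities of Griffiths and GHS hold. For $h\ge0$, correlations are nonnegative, increasing in $L$ and $h$, and decreasing in $b$, and $\Lambda_L'''(h)\le0$.

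The terminal condition in \eqref{PDE} is a multiple of the log-Laplace transform of a compactly supported measure, so the standard theory of the Parisi PDE applies. See \cite{AC,JT} for $\log\cosh$ and \cite{Chen1} for general spins. All $x$-derivatives of $\Phi$ of positive order are bounded and continuous, they depend continuously on the data, and It\^o's formula applies to them.

Fix a Parisi pair. Write $B,C,D,A$ for the first four $x$-derivatives of $\Phi$, and $B_u=B(u,X_u)$ and so on. Then
\begin{equation}\label{ito}
dB_u=C_u\,dW_u,\quad dC_u=D_u\,dW_u-mC_u^2\,du,\quad dD_u=A_u\,dW_u-3mC_uD_u\,du .
\end{equation}
Put $\Gamma(u)=\E B_u^2$. Then $\Gamma'=\E C_u^2$, and for almost every $u$,
\begin{gather}
(\E C_u)'=-m\Gamma',\qquad \Gamma''=\E D_u^2-2m\,\E C_u^3,\label{G2}\\
(\E D_u^2)'-2m\,(\E C_u^3)'=\Theta(u):=\E\big[A_u^2-12mC_uD_u^2+6m^2C_u^4\big].\label{G3}
\end{gather}
Suppose $m$ is constant on $[q,q')$, and let $T=q'-q$. By the Cole--Hopf transformation, given $X_q=y$ the variable $X_{q'}$ has density proportional to $\exp(-\frac{(x-y)^2}{2T}+m\Phi(q',x))$. Differentiating $B(q,y)=\E[B_{q'}\mid X_q=y]$ in $y$ gives
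\begin{equation}\label{cov}
T\,C(q,y)=\Cov(X_{q'},B_{q'}\mid X_q=y).
\end{equation}

The first lemma is the criterion of \cite{AC}.

\begin{lemma}\label{crit}
For every $q\in\supp\mu$ we have $\Gamma(q)=q$ and $\Gamma'(q)\le1$.
\end{lemma}
\begin{proof}
Linearizing \eqref{PDE} shows that the derivative of $\cP(K,\cdot)$ at $\mu$ toward $\mu'$ is $\frac{\beta^2}2\int F\,d(\mu'-\mu)$, where $F(q)=\int_q^1(\Gamma(u)-u)\,du$. By \eqref{P1}, each support point minimizes $F$ on $[0,1]$. The point $1$ is not a minimizer, since $\Gamma(1)<1$. Also $F'(0)=0$, since $\Phi$ is even in $x$. So $F'=0$ and $F''\ge0$ at every minimizer.
\end{proof}

Let $L=K-q_\mu\ge0$. By rotation invariance, $\la\sigma(t)\ra_{L,h}=B(q_\mu,h)$. Writing a semicolon for covariance, we obtain from \eqref{P2} and $\Gamma(q_\mu)=q_\mu$ that
\begin{equation}\label{L}
L(t)=\E\la\sigma(0);\sigma(t)\ra_{L,X_{q_\mu}},\qquad\int_\T L=\E C_{q_\mu}\le1 .
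\end{equation}

\begin{lemma}\label{basic}
Let $0\le u\le q_\mu$.
\begin{enumerate}[(a)]
\item $C(u,\cdot)$ is even, positive, nonconstant, and nonincreasing on $[0,\infty)$.
\item $|X_u|$ stochastically dominates $|W_u|$.
\item $\E B_u^4\le3(\E B_u^2)^2$. The same holds if $X$ is restarted from $0$ at any time before $u$.
\item $0\in\supp\mu$, and $m(q)(q_\mu-q)\le1$ for every $q\in\supp\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At time $q_\mu$, $C$ is a positive variance, and $D\le0$ on $[0,\infty)$ by GHS. Start the diffusion at $(u,x)$ with $x>0$. By \eqref{ito}, $Ce^{\int mC}$ and $De^{3\int mC}$ are bounded martingales. The first gives $C(u,x)>0$. Stopping the second when $X$ reaches $0$, where $D$ vanishes, gives $D(u,x)\le0$. Since $B$ is bounded, $C$ is not constant.

(b) The drift has the sign of $X$. By Tanaka's formula, $|X_u|\ge\sup_{v\le u}(\widetilde W_u-\widetilde W_v)$ for a Brownian motion $\widetilde W$. The right side has the law of $|W_u|$.

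(c) As functions of $|x|$, $B^2$ increases and $C^2$ decreases. Chebyshev's association inequality gives $(\E B_u^4)'=6\,\E B_u^2C_u^2\le6\,\E B_u^2\,(\E B_u^2)'$. Now integrate.

(d) Suppose $q=\min\supp\mu>0$. Then $\Gamma''=\E D_u^2>0$ on $(0,q)$. Since $\Gamma(0)=0$ and $\Gamma(q)=q$, we get $\Gamma'(q)>1$, contradicting Lemma \ref{crit}. Hence $0\in\supp\mu$ and $C(0,0)\le1$. For $q\in\supp\mu$, \eqref{G2} now gives
\[
m(q)(q_\mu-q)\le\int_q^{q_\mu}m\Gamma'\le C(0,0)\le1.\qedhere
\]
\end{proof}

The following two results are proved in \S\ref{tech}.

\begin{theorem}\label{hardy}
If $0<u\le q_\mu$ and $m(u)\sqrt{u\Gamma(u)}\le1/50$, then $\Theta(u)\ge6m(u)^2\,\E C_u^4$.
\end{theorem}

\begin{theorem}\label{hermite}
There is a universal $\eta>0$ with the following property. Let $f$ be smooth and even with bounded derivatives, and let $f''$ be nonnegative and nonincreasing on $[0,\infty)$. Let $\E_f$ be expectation under the density proportional to $e^{-x^2/2+f(x)}$. Put $s=(\E_ff'^2)^{1/2}$, and assume that $s\ge1/100$ and $\E_ff'^4\le3s^4$. Then
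\[
\E_ff''^2>(1+\eta)s^2\qquad\text{or}\qquad\E_f[xf']>(1+\eta)s .
\]
\end{theorem}

\subsection{Exclusion of gaps and proof of Theorem \ref{main}}
Assume $q_\mu>0$. A \emph{gap} is an interval $(q,q')$ that is disjoint from $\supp\mu$ and has both endpoints in $\supp\mu$. On a gap, $m=m(q)$ is constant, and it is positive because $0\in\supp\mu$. Put $T=q'-q$. We rule out two cases, with a small universal $\varepsilon\le1/2$ chosen in the first.

\subsubsection{Case I: $mq'>1/50$ and $q\le\varepsilon q'$}
We compare $X$ with the diffusion restarted from $0$ at time $q$. Let $\rho_0$ be the law of the latter at time $q'$, and let $\E_0$ be its expectation. Given $X_q=y$, the law of $X_{q'}$ is $e^{xy/T}\rho_0(dx)/Z(y)$, where
\[
\log Z(y)=\frac{y^2}{2T}+m\big(\Phi(q,y)-\Phi(q,0)\big)\le\frac{y^2}{2T}+m\,yB(q,y).
\]
Lemma \ref{basic}(d) gives $mq\le mT\le1$. Since $\Gamma\le q$ on $[0,q]$, we have $(\E X_q^2)^{1/2}\le\sqrt q+mq\sqrt q\le2\sqrt q$. Therefore $\E\log Z(X_q)\le2q/T+2mq\le4q/T$. With $\theta=e^{-4q/T}\ge e^{-8\varepsilon}$, Jensen's inequality gives
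\[
\E Z(X_q)^{-1}\ge\theta,\qquad\E Z(X_q)^{-2}\ge\theta^2 .
\]

As $X_q$ is symmetric, the law of $X_{q'}$ has density $\E[\cosh(xX_q/T)/Z(X_q)]\ge\theta$ with respect to $\rho_0$. So it is the sum of $\theta\rho_0$ and a positive measure of mass $1-\theta$. We have $\E C_{q'}^2\le1$, $\E B_{q'}^2=q'$ and $\E B_{q'}^4\le3q'^2$. Applying Cauchy--Schwarz to the second measure, we obtain
\begin{equation}\label{I1}
\E_0C_{q'}^2\le\theta^{-1},\qquad\E_0B_{q'}^2\ge q'\big(1-\sqrt{3(1-\theta)}\big).
\end{equation}
Next, \eqref{cov} and the symmetry of $\rho_0$ give
\[
TC(q,y)=\frac1{2Z(y)^2}\iint(x-x')\big(B(q',x)-B(q',x')\big)\cosh\frac{(x+x')y}T\,d\rho_0\,d\rho_0\ge\frac{TC(q,0)}{Z(y)^2}.
\]
Since $\E C_q\le1$, it follows that $C(q,0)\le\theta^{-2}$.

Take $f(x)=m\Phi(q',\sqrt T x)$, so that $\E_f$ describes $X_{q'}/\sqrt T$ under $\E_0$. By \eqref{I1} and \eqref{cov},
\[
s^2\ge m^2Tq'\big(1-\sqrt{3(1-\theta)}\big),\qquad\E_ff''^2\le\frac{m^2T^2}\theta,\qquad\E_f[xf']=mTC(q,0)\le\frac{mT}{\theta^2}.
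\]
Lemma \ref{basic}(a),(c) give the monotonicity of $f''$ and the fourth moment bound. Recall that $q'/2\le T\le q'$ and $mq'>1/50$. If $\varepsilon$ is small enough in terms of $\eta$ alone, then $s\ge1/100$ and both alternatives of Theorem \ref{hermite} fail. Thus Case I cannot occur.

\subsubsection{Case II: $mq'\le1/50$}
On the gap we have $u\Gamma(u)\le q'^2$, so $\Gamma'''=\Theta>0$ by Theorem \ref{hardy}. Hence $\Gamma'$ is strictly convex on $[q,q']$. It is at most $1$ at both endpoints, so $\Gamma(q')-\Gamma(q)<q'-q$. This contradicts Lemma \ref{crit}.

\subsubsection{Conclusion}\label{concl}
By the two cases and Lemma \ref{basic}(d), every gap satisfies
\[
q>\varepsilon q'>\frac{\varepsilon}{50m}\ge\frac{\varepsilon(q_\mu-q)}{50}.
\]
So $q>\kappa q_\mu$, where $\kappa=\varepsilon/(50+\varepsilon)$. Since $0\in\supp\mu$, this proves $[0,\kappa q_\mu]\subset\supp\mu$.

Let $[0,q_0]$ be any interval in the support. There $\Gamma'=1$. By \eqref{G2} and right continuity,
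\begin{equation}\label{quot}
m(u)=\frac{\E D_u^2}{2\,\E C_u^3}\qquad(0\le u<q_0).
\end{equation}
Thus $m$ is continuous on $[0,q_0)$ and $m(0)=0$. We now bootstrap as in \cite{AC}. By It\^o's formula, the expectation of a polynomial in the $x$-derivatives of $\Phi$ has derivative $e_0+me_1$, where $e_0,e_1$ are expectations of the same kind. Induction in \eqref{quot} shows that $m$ is smooth. Differentiating \eqref{quot} gives $2m'\,\E C_u^3=\Theta$. For $0<u<\kappa q_\mu$ we have $0<m(u)u\le u/(q_\mu-u)\le1/50$, so $m'(u)>0$ by Theorem \ref{hardy}. This proves (i).

Since $\Gamma'(0)=1$, equations \eqref{G2} and \eqref{L} give
\[
1=C(0,0)=\E C_{q_\mu}+\int_0^{q_\mu}m\Gamma'=\int_\T(K-q_\mu)+\beta\int(q_\mu-q)\,d\mu(q).
\]
This is (ii). Part (iii) is Lemma \ref{basic}(d).\qed

\subsection{Proof of Corollary \ref{phase}}
We need an inequality of Simon--Lieb type for covariances in a field. It is proved in \S\ref{tech}.

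\begin{lemma}\label{simon}
Let $J,\delta\ge0$ be even continuous functions on $\T$, let $h\in\mathbb R$, and let $F(t)=\la\sigma(0);\sigma(t)\ra_{J+\delta,h}$. Then $F\le G_J+G_J*\delta*F$.
\end{lemma}

Take $J=0$, $h=0$, $\delta=K^{(n)}$ and $b\ge2$. The lemma gives $\int K^{(n+1)}\le\frac12(1+\int K^{(n)}\int K^{(n+1)})$. By induction $\chi\le1$, so $b_c\le2$.

\begin{proof}[Proof of Corollary \ref{phase}]
Write $q=q_\mu$ and $L=K-q$.

(a) By \eqref{P2} and Griffiths' inequality, $L\ge(G_L-q)_+$. The map $L\mapsto G_L$ is increasing on nonnegative kernels and $\beta^2$-Lipschitz in the uniform norm. By induction, $L\ge K^{(n)}-c_nq$ with constants $c_n=c_n(\beta)$. So \eqref{L} gives $\int K^{(n)}\le1+\beta c_nq$. Choosing $n$ with $\int K^{(n)}>1$ proves $q_*>0$, and Theorem \ref{main} applies.

For the explicit bound, compare with $L=0$ to get $B(q,h)\ge h\tanh(\beta b)/\sqrt{h^2+b^2}$ for $h\ge0$. Let $g$ be a standard Gaussian. By Lemma \ref{basic}(b) and Jensen's inequality with weight $g^2$,
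\[
q=\Gamma(q)\ge\tanh^2(\beta b)\,\E\frac{qg^2}{qg^2+b^2}\ge\frac{q\tanh^2(\beta b)}{3q+b^2}.
\]

(b) Suppose $\chi\le1$ and $q>0$, and let $S=\supp\mu$. Since $C_q$ is not constant, $\int L=\E C_q<\Gamma'(q)^{1/2}\le1$. Apply Lemma \ref{simon} with $J=\min(L,K_\circ)$, $\delta=(L-K_\circ)_+$ and $h=X_q$, and average using \eqref{L}. As $G_J\le K_\circ$, we get $L\le K_\circ+K_\circ*\delta*L$. Hence $\int\delta\le\chi\int L\int\delta$, which forces $\delta=0$. It follows that
\[
C(q,\cdot)\le C(q,0)=\int G_L\le\chi\le1 .
\]
Therefore $\Gamma'(q)<1$, and $q$ is isolated in $S$. Let $a$ be the preceding point of $S$. Both $B(q,x)$ and $x-B(q,x)$ are nondecreasing and nonconstant in $x$, so they are strictly positively correlated given $X_a$. By \eqref{cov},
\[
q-a=\E\Var(B_q\mid X_a)<\E\Cov(X_q,B_q\mid X_a)=(q-a)\,\E C_a\le q-a,
\]
a contradiction.

(c) Take Parisi pairs $(K_j,\mu_j)$ at fields $b_j\uparrow b_c$. We claim that $q_{\mu_j}\to0$. The two-point function in \eqref{P2} at field $h$ has Lipschitz constant $O(e^{2\beta|h|})$, and $X$ has bounded drift. So the $K_j$ are uniformly Lipschitz. Along a subsequence, $(K_j,\mu_j)\to(K,\mu)$, and $\supp\mu_j$ converges in the Hausdorff metric to a closed set $S\supset\{0\}\cup\supp\mu$. By continuity, the conclusion of Lemma \ref{crit} holds on $S$, and \eqref{P2} holds with $q=\max S$ in place of $q_\mu$. The proof of (b) used nothing else, so $\max S=0$. This proves the claim.

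Once $\beta q_\mu\le1/50$, every gap would fall under Case II. Hence $\supp\mu=[0,q_\mu]$, and \S\ref{concl} gives a smooth density on $[0,q_\mu)$. In \eqref{quot} we have $\E C_u^3\ge(\E C_u^2)^{3/2}=1$ and $\E D_u^2\le\|A\|_\infty^2\,\E X_u^2=O(u)$. So $\mu([0,q_\mu))=O(q_\mu)<1$, and $q_\mu$ is an atom.
\end{proof}

\subsection{Proof of Theorems \ref{hardy} and \ref{hermite} and of Lemma \ref{simon}}\label{tech}

\begin{proof}[Proof of Theorem \ref{hardy}]
We factor the density $\rho$ of $X_u$ as in \cite{Lop}. By Girsanov's theorem and \eqref{PDE},
\[
\rho(x)=\frac{e^{-x^2/2u+m(u)\Phi(u,x)}}{\sqrt{2\pi u}}\;\E\Big[\exp\Big(-\beta\int_{[0,u]}\Phi(v,W_v)\,d\mu(v)\Big)\,\Big|\,W_u=x\Big].
\]
The last factor is even. It is log-concave by Pr\'ekopa's theorem, because each $\Phi(v,\cdot)$ is convex. Hence $-\rho'/\rho\ge x/u-mB$ for $x>0$.

Expand $\int_0^\infty(A-D/2x)^2\rho\ge0$ and integrate the cross term by parts, using $A=\partial_xD$ and $D(u,0)=0$. This gives
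\[
\int_0^\infty A^2\rho\ge\int_0^\infty D^2\Big(\frac1{4x^2}+\frac1{2u}-\frac{mB}{2x}\Big)\rho .
\]
By Lemma \ref{basic}(b), $\mathbb P(|X_u|\ge\sqrt u)>1/4$, so $B(u,\sqrt u)\le2\sqrt{\Gamma(u)}$. Let $M=\max(1/x,1/\sqrt u)$. Since $B$ is increasing and concave on $[0,\infty)$, we have $C\le B/x\le2\sqrt{\Gamma(u)}\,M$. Therefore
\[
12mC+\frac{mB}{2x}\le25m\sqrt{\Gamma(u)}\,M\le\frac M{2\sqrt u}\le\frac1{4x^2}+\frac1{2u}.
\]
Thus $\E A_u^2\ge12m\,\E C_uD_u^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hermite}]
Suppose that both alternatives fail along a sequence of functions with $\eta\to0$. Let $c=\E_ff''\ge0$. Integration by parts gives $\E_f[xf']=c+s^2$. Hence
\[
s\le1+o(1),\qquad c\le s-s^2+o(1).
\]
Put $\tau=s-s^2/4$.

\emph{Step 1: Hermite expansion.} In this proof, $[\cdot,\cdot]$ and $|\cdot|_2$ denote the inner product and norm for the standard Gaussian measure. Let $w=e^{f/2}/|e^{f/2}|_2$, and let
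\[
v=\frac{2w''}s=\frac ws\Big(f''+\frac{f'^2}2\Big)\ge0 .
\]
Chebyshev's association inequality gives $\E_f[f''f'^2]\le cs^2$. Using also $\E_ff'^4\le3s^4$, we find
\begin{equation}\label{h1}
|w'|_2^2=\frac{s^2}4,\qquad|v|_2^2\le1+c+\frac{3s^2}4+o(1)\le1+\tau+o(1),\qquad[w,v]=\frac cs+\frac s2\le1-\frac s2+o(1).
\end{equation}
Let $w_n,v_n$ be the coefficients in the orthonormal Hermite basis. Only even $n$ occur, and
\[
w_{n+2}=\frac{s\,v_n}{2\sqrt{(n+1)(n+2)}}.
\]
The first identity in \eqref{h1} says that $\sum v_n^2/(n+1)=1$. Put $r^2=\sum_{n\ge4}v_n^2$ and $d=v_2^2/3+r^2/5$. Then $v_0,w_0\in[0,1]$, and
\begin{equation}\label{h2}
\tfrac23v_2^2+\tfrac45r^2\le\tau+o(1),\qquad v_0^2\ge1-d,\qquad w_0^2\ge1-\frac{s^2}8 .
\end{equation}
By Cauchy--Schwarz,
\[
\frac2s\Big|\sum_{n\ge4}w_nv_n\Big|\le r\Big(\frac{v_2^2}{12}+\frac{r^2}{30}\Big)^{1/2}\le\frac{v_2^2}8+\frac{13r^2}{60}\le\frac{13}{48}\tau+o(1).
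\]
So the last inequality in \eqref{h1} yields, with $z=\max(-v_2,0)$,
\begin{equation}\label{h3}
1\le\frac2s(1-w_0v_0)+\frac z{\sqrt2}+\frac{13}{48}\tau+o(1).
\end{equation}

\emph{Step 2: two consequences of positivity.} We have $-\sqrt2\,v_2=[v,1-x^2]$. A direct integration gives $|(1-x^2)_+|_2^2=0.397\ldots<2/5$. Since $v\ge0$, it follows that
\begin{equation}\label{h4}
z^2\le(1+\tau)/5+o(1).
\end{equation}
Also $v\ge wf'^2/(2s)$ and $sv_0=2[w',x]=[w,xf']$. By Cauchy--Schwarz and $w_0\le1$, we get $[v,x^2]\ge[w,xf']^2/(2s)=sv_0^2/2$. Hence
\begin{equation}\label{h5}
-\sqrt2\,v_2\le v_0-sv_0^2/2\le1-s/2+o(1).
\end{equation}

\emph{Step 3: contradiction.} Pass to a subsequence along which $s,w_0,v_0,v_2,r$ converge. The limits satisfy \eqref{h2}--\eqref{h5} without error terms, with $0<s\le1$ and $\tau\le\min(s,3/4)$. From \eqref{h2},
\[
d\le\frac\tau2\le\frac38,\qquad d\le\frac\tau4+\frac{v_2^2}6,\qquad1-v_0\le0.56\,d,\qquad1-w_0\le\frac{s^2}{15}.
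\]
Thus \eqref{h3} implies
\[
1\le\Xi:=\frac{1.12\,d}s+\frac{2s}{15}+0.28\,\tau+\frac z{\sqrt2}.
\]
If $v_2\ge0$, then $\Xi\le0.56+0.14+0.21<1$. If $v_2=-z<0$, we consider three ranges of $s$.
\begin{itemize}
\item For $s\le1/5$, use $d\le s/2$ and \eqref{h4}. Then $\Xi\le0.56+0.027+0.056+0.347<1$.
\item For $1/5\le s\le1/2$, \eqref{h4} gives $d\le s/4+(1+s)/30$ and $z/\sqrt2\le(1+s/2)/\sqrt{10}$. Then $\Xi\le0.634+0.038/s+0.572\,s$. This function is convex and is at most $0.996$ at both endpoints.
\item For $1/2\le s\le1$, \eqref{h5} gives $z/\sqrt2\le1/2-s/4$ and $z^2\le9/32$. So $1.12\,d/s\le0.385$, and $\Xi\le0.885+0.164\,s-0.07s^2\le0.979$.
\end{itemize}
In all cases $\Xi<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{simon}]
By discretization and symmetry, it suffices to treat a finite ferromagnet with couplings $J+\delta$ and field $h\ge0$. We use random currents, with $J$ and $\delta$ on parallel edges and the field on edges to a ghost vertex. A current $n$ has sources $\partial n$ and weight $w(n)=\prod_ec_e^{n_e}/n_e!$, where $c_e$ is the coupling of $e$. Write $ij$ for $\{i\}\triangle\{j\}$. The switching lemma \cite[Lemma 2.2]{ADS} states that, for currents $n$ on a graph and $n'$ on a subgraph,
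\[
\sum_{\partial n=Y,\ \partial n'=ij}w(n)w(n')=\sum_{\partial n=Y\triangle ij,\ \partial n'=\emptyset}w(n)w(n')\,\mathbf 1\{n+n'\text{ connects }i\text{ to }j\text{ in the subgraph}\}.
\]

First let $h=0$, and let the subgraph consist of the $J$-edges. Up to the product of the two partition functions, $G_{J+\delta}(i,j)-G_J(i,j)$ is the weight of the pairs with $\partial n=ij$ and $\partial n'=\emptyset$ in which the $J$-cluster of $i$ misses $j$. By parity, some $\delta$-edge $kl$ with $k$ in this cluster has $n_{kl}\ge1$. Lower $n_{kl}$ by one. The old weight is at most $\delta_{kl}$ times the new one, and $i$ is still connected to $k$ by $J$-edges. Switching the sources $ik$ to $n'$ gives
\begin{equation}\label{zero}
G_{J+\delta}(i,j)\le G_J(i,j)+\sum_{k,l}G_J(i,k)\,\delta_{kl}\,G_{J+\delta}(l,j).
\end{equation}

Now let $h>0$, and take both currents on the whole graph. Then $\la\sigma_i;\sigma_j\ra$ is the normalized weight of the pairs with $\partial n=ij$ and $\partial n'=\emptyset$ in which $i$ is not connected to the ghost. As in \cite{AF}, condition on the set $S$ of vertices not connected to the ghost. The currents inside $S$ are constrained only by their sources, so
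\[
\la\sigma_i;\sigma_j\ra=\sum_S\pi(S)\,G^S_{J+\delta}(i,j).
\]
Here $\pi$ is the law of $S$ for two sourceless currents, and $G^S$ is the zero-field two-point function on $S$, extended by zero. Apply \eqref{zero} on $S$, use $G_J^S\le G_J$, and average over $S$.
\end{proof}

\section{Proof of Theorem \ref{overlap} and Corollary \ref{nogap}}

In this section $Z_N$ and $\la\cdot\ra$ include the perturbation \eqref{pert}. A prime on either means that $U_N$ is replaced by $\sqrt{N/(N+1)}\,U_N$. We say that a quantity \emph{concentrates} if it differs from its mean by $o(1)$ in $L^1(\E\la\cdot\ra)$.

\subsection{Reflection positivity}
Let $n(u)$ be the total number of jumps of $\sigma$ in $[0,u]$.

\begin{lemma}\label{RP}
The following hold for $\la\cdot\ra$ and for $\la\cdot\ra'$, with $c=c(\beta,b)$.
\begin{enumerate}[(a)]
\item $\E\la n(u)^2\ra\le c(N^2u^2+1)$.
\item $\E\la(R(s,t)-R)^2\ra\le c/N$ for all $s,t$.
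\item $\la Q(0,t)^k\ra\ge\la R^k\ra$ for all $t$ and all integers $k\ge1$.
\item If every $(y_k,Q)$ concentrates along a sequence $(N,\mathbf x^N)$, then $Q(s,t)$ concentrates, uniformly in $s,t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the disorder. Let $\xi_{ik}$ be independent centered Gaussian processes on $\T$ with covariance $y_k(s-t)$. They are periodic Ornstein--Uhlenbeck processes, and are constant in time for $k=0$. Replace the second sum in \eqref{pert} by
\[
\sum_{i,k}\lambda_k\int_\T\xi_{ik}\sigma_i,\qquad\text{where }N\lambda_k^2/2=N^{2/3}2^{-k}x_k'.
\]
This defines a Gibbs measure for $\omega=(\sigma,\xi)$ with the same $\sigma$-marginal. It is invariant under rotations of $\T$ and under the reflection $\vartheta:t\mapsto-t$. Its weight is local in time. So, given $\omega(0)$ and $\omega(\beta/2)$, the two halves of $\omega$ are independent and have the same law after reflection. For every square-integrable function $F$ of $\omega|_{[0,\beta/2]}$ we obtain reflection positivity \cite{FILS} in the form
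\begin{equation}\label{rp}
\la F\cdot\vartheta F\ra\ge\la F\ra^2 .
\end{equation}

Taking $F=f(\omega(t/2))$ gives $\la f(\omega(0))f(\omega(t))\ra\ge\la f(\omega(0))\ra^2$. Summing over $f=\sigma_{i_1}\cdots\sigma_{i_k}$ proves (c).

Taking $F=f(\omega(s))-f(\omega(t))$ shows that $d_f(t)=\la(f(\omega(0))-f(\omega(t)))^2\ra$ is concave on $[0,\beta]$. It vanishes at $0$ and is symmetric about $\beta/2$. Hence
\begin{equation}\label{conc}
\sup_td_f(t)\le\frac\beta u\,d_f(u)\qquad(0<u\le\beta/2).
\end{equation}

Taking $F=e^{n(u)}$ gives $\la e^{n(u)}\ra^2\le\la e^{n(2u)}\ra$. Let $\mathcal H$ be the full exponent of the path integral in $\sigma$, and put $Y=2\sup|\mathcal H|/(\beta N)+eb$. Then $\E Y^2\le c$ and $\la e^{n(\beta)}\ra\le e^{\beta NY}$. So $\la e^{n(u)}\ra\le e^{uNY}$ for $u=\beta2^{-j}$. Markov's inequality and monotonicity in $u$ give (a).

For (b), apply \eqref{conc} with $f=\tau\cdot\sigma/N$ and $u=\beta/N$. This gives $d_f\le4\la n(\beta/N)^2\ra/N$, uniformly in $\tau\in\{\pm1\}^N$. Now move the time argument of each replica in turn, conditioning on the other.

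For (d), fix $k$ and put $a(s)=\int_\T y_k(t-s)Q(s,t)\,dt$. Take $f=N^{-1}\sum_i\sigma_i\xi_{ik}$. Given $\sigma$, the variable $f(\omega(s))$ has mean $\lambda_ka(s)$ and variance $1/N$. So \eqref{conc} gives
\[
\la(a(0)-a(s))^2\ra\le\frac\beta u\Big(\la(a(0)-a(u))^2\ra+\frac4{N\lambda_k^2}\Big).
\]
We have $|a(0)-a(u)|\le c_k(u+n(u)/N)$ and $N\lambda_k^2\to\infty$. Letting $N\to\infty$ and then $u\to0$ shows that $\sup_s\E\la(a(0)-a(s))^2\ra\to0$. Since $\int a=(y_k,Q)$, it follows that $a(0)$ concentrates.

Write $a(0)=F+\vartheta F$ with $F=\int_0^{\beta/2}y_k(t)Q(0,t)\,dt$. By \eqref{rp}, the Gibbs variance of $F$ is at most half that of $a(0)$. Also $\la F\ra=\la a(0)\ra/2$. So $F$ concentrates. The $y_k$ span the polynomials in $\cosh(t-\beta/2)$, which are dense in $C[0,\beta/2]$. Thus every continuous average of $Q(0,\cdot)$ over $[0,\beta/2]$ concentrates. By (a), so does $Q(0,t)$, uniformly in $t\in[0,\beta/2]$. Rotations and reflection complete the proof.
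\end{proof}

Part (a) gives $|K_N(s)-K_N(t)|\le c(|s-t|+1/N)$, which proves the relative compactness in Theorem \ref{overlap}.

\subsection{The cavity computation}
We follow the scheme of Aizenman, Sims and Starr and Guerra's interpolation, as presented in \cite[Chapter 3]{Pan}. Put $\Delta_N(\mathbf x)=\E\log Z_{N+1}-\E\log Z_N$.

The perturbations for $N$ and $N+1$ spins differ by $O(N^{-1/3})$, both in their covariances and in their deterministic parts. By interpolation, exchanging them changes $\E\log Z$ and averages of bounded functions by $o(1)$. Separating the last spin $\epsilon$ then gives
\begin{equation}\label{ASS}
\Delta_N=\E\log\Big\la\int e^{\int_\T\epsilon(t)z(\sigma(t))dt}\,d\nu(\epsilon)\Big\ra'-\E\log\Big\la e^{\int_\T\zeta(\sigma(t))dt}\Big\ra'+o(1).
\end{equation}
Here $z$ and $\zeta$ are independent Gaussian fields on $\{\pm1\}^N$ with covariances $\frac N{N+1}R$ and $\frac N{2(N+1)}R^2$. In particular, $\Delta_N$ is uniformly bounded.

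Consider the three systems $Z_N$, $Z'_N$ and $Z_{N+1}$. For each, $\log Z$ is convex in every coordinate of $\mathbf x$ and has fluctuations $O(N^{1/2})$, and its mean has derivatives $O(N^{2/3})$. The three means differ by $O(1)$. These bounds persist when a coordinate ranges over $[0,3]$. The convexity argument of \cite[\S3.2]{Pan} therefore gives the following, on average over $\mathbf x$.
\begin{enumerate}[(R1)]
\item In each system, every $(y_k,Q)$ and every $N^{-1/3}\int V_j(\sigma(t))\,dt$ concentrates.
\item The mean of each of these quantities is the same in the three systems, up to $o(1)$.
\end{enumerate}
Combining the errors with summable weights, we get $e_N(\mathbf x)\ge0$ with $\int e_N\,d\mathbf x\to0$ such that (R1) and (R2) hold along any sequence with $e_N(\mathbf x^N)\to0$.

\begin{lemma}\label{cavity}
Suppose that $e_N(\mathbf x^N)\to0$ and $(K_N,\mu_N)\to(K,\mu)$ along a subsequence. Then $\mu$ is supported in $[0,1]$, \eqref{P2} holds, $\Delta_N\to\cP(K,\mu)$, and $p\le\inf_{\mu'}\cP(K,\mu')$.
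\end{lemma}
\begin{proof}
By (R1), (R2) and Lemma \ref{RP}, in all three systems $Q$ converges to $K$ and $R(s,t)-R\to0$. Integrate the fields $V_j$ by parts. The self-overlap terms are asymptotically constant. So (R2) shows that the overlap law tends to $\mu$ in all three systems, and (R1) gives the Ghirlanda--Guerra identities for the overlaps at time $0$.

By \cite[Chapter 2]{Pan}, these identities imply that $\mu$ is supported in $[0,1]$. They also imply that the limiting overlap array is a limit of arrays of Ruelle probability cascades whose overlap laws tend to $\mu$. Lemma \ref{RP}(c) gives $K(t)^k\ge\int q^k\,d\mu$ for all $k\ge1$. Hence $K\ge q_\mu$.

\emph{The increment.} Let $Y_1(\sigma)$ be the integral over $\epsilon$ in \eqref{ASS}, and let $Y_2(\sigma)=\exp\Lambda_{K-1}(z(\sigma(0)))$. For all $i,j\in\{1,2\}$, the Gaussian average of $Y_i(\sigma^1)Y_j(\sigma^2)$ equals
\[
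\iint\exp\Big(\tfrac12(K,\epsilon^1\otimes\epsilon^1)+\tfrac12(K,\epsilon^2\otimes\epsilon^2)+R\int\epsilon^1\int\epsilon^2\Big)d\nu(\epsilon^1)\,d\nu(\epsilon^2),
\]
up to an error that vanishes in $L^1$. So $\E(\la Y_1-Y_2\ra')^2\to0$. The negative moments of $\la Y_i\ra'$ are bounded by Jensen's inequality. We may therefore replace $Y_1$ by $Y_2$ in \eqref{ASS}. In the same way, we may replace $\int\zeta(\sigma(t))\,dt$ by $\beta\zeta(\sigma(0))+(\|K\|^2-\beta^2)/4$.

Both terms are now continuous functionals of the law of the scalar overlap array, by the truncation argument of \cite[Theorem 1.3]{Pan}. Evaluating them on the cascades gives the limits $\beta\Phi(0,0)$ and $\frac14\|K\|^2-\frac{\beta^2}4\int q^2d\mu$. Thus $\Delta_N\to\cP(K,\mu)$.

\emph{Self-consistency.} Fix $t$ and repeat the computation of the first term with $d\nu(\epsilon)$ multiplied by $e^{\lambda\epsilon(0)\epsilon(t)}$. We obtain convex functions of $\lambda$ converging to $\beta\Phi^\lambda(0,0)$, where $\Phi^\lambda$ has the modified terminal condition. By symmetry between sites, their derivatives at $\lambda=0$ equal $K_{N+1}(t)+o(1)$. The function $\partial_\lambda\Phi^\lambda|_{\lambda=0}$ solves the linearization of \eqref{PDE}, so it is a martingale along $X$. Evaluating it at time $q_\mu$ gives the equality in \eqref{P2}.

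\emph{The upper bound.} Let $\mathcal D=\{\|Q-K\|\le\delta\}$, and let $p_N(\mathcal D)$ be the unperturbed free energy restricted to $\mathcal D$. Since $\E\la\mathbf 1_{\mathcal D}\ra\to1$, Gaussian concentration gives $p_N(\mathcal D)\to p$ along our subsequence.

Take a cascade $(v_\alpha)$ with overlaps $q_{\alpha\alpha'}$ of law $\mu'$ and with $q_{\alpha\alpha}=1$. Such laws are dense. Let $z_i(\alpha)$ and $\zeta(\alpha)$ be independent Gaussian fields with covariances $q_{\alpha\alpha'}$ and $\beta^2q_{\alpha\alpha'}^2/2$. For $\sigma\in\mathcal D$, interpolate with the exponent
\[
\sqrt\theta\Big(\int_\T U_N(\sigma(t))\,dt+\sqrt N\zeta(\alpha)\Big)+\sqrt{1-\theta}\sum_iz_i(\alpha)\int_\T\sigma_i .
\]
The derivative of the free energy in $\theta$ is
\[
\tfrac14\E\big\la\|Q-1\|^2-\|R(\cdot,\cdot)-q_{\alpha^1\alpha^2}\|^2\big\ra_\theta\le\tfrac14\|K-1\|^2+O(\delta).
\]
At $\theta=1$ the free energy is $p_N(\mathcal D)+\frac{\beta^2}4(1-\int q^2d\mu')$. At $\theta=0$, add $\frac N2(K-1,Q-K)=O(N\delta)$ to the exponent and drop the constraint. The sites decouple, and we get the upper bound $\beta\Phi(0,0)-\frac12(K-1,K)+O(\delta)$, with $\Phi$ computed from $\mu'$. Altogether $p\le\cP(K,\mu')+O(\delta)$. Let $\delta\to0$.
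\end{proof}

\begin{proof}[Proof of Theorem \ref{overlap}]
By Lemma \ref{cavity} and compactness, $\liminf\Delta_N(\mathbf x^N)\ge p$ along any subsequence with $e_N(\mathbf x^N)\to0$. Hence $\int(\Delta_N-p)_-\,d\mathbf x\to0$. The increments telescope, so the Ces\`aro means of $\int\Delta_N\,d\mathbf x$ tend to $p$. Thus
\[
\epsilon_N=\int\big(|\Delta_N-p|+e_N\big)\,d\mathbf x
\]
tends to zero in Ces\`aro mean, and therefore along a set $\mathcal N$ of density one. For $N\in\mathcal N$, let $\Omega_N$ be the set where the integrand is at most $\sqrt{\epsilon_N}$. Its measure is at least $1-\sqrt{\epsilon_N}$. By Lemma \ref{cavity}, every limit point satisfies \eqref{P2} and $\cP(K,\mu)=p\le\inf_{\mu'}\cP(K,\mu')$, which is \eqref{P1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nogap}]
By spin-flip symmetry, we may assume that $I$ contains a point $q\in[0,\kappa q_*]$. Choose an open interval $I'\ni q$ whose closure lies in $I$. By Theorem \ref{overlap}, Theorem \ref{main} and Corollary \ref{phase}(a), $\mu_N(I')$ stays bounded away from zero as $N\to\infty$ in $\mathcal N$.

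So, with probability bounded below, the logarithm of the two-replica partition function restricted to $\{R\in I'\}$ is within $O(1)$ of $2\log Z_N$. Both have fluctuations $O(\sqrt N)$, so their means differ by $O(\sqrt N)$. Removing the perturbation changes each mean by $O(N^{2/3})$. This proves the claim for $I'$ along $\mathcal N$.

For general $N$, choose $n\in\mathcal N$ with $0\le N-n=o(N)$. Deleting $N-n$ spins changes the covariance of the Hamiltonian by $o(N)$ and the overlap by $o(1)$. Gaussian interpolation then transfers the lower bound from $(n,I')$ to $(N,I)$. The upper bound is trivial.
\end{proof}

\end{document}
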